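\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fB}{{\mathfrak B}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\fN}{{\mathfrak N}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\sG}{{\mathsf G}}
\newcommand{\vir}{{\rm vir}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\td}{\operatorname{td}}
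\newcommand{\rk}{\operatorname{rk}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title[Overconvergence by Quantum Riemann--Roch]{Overconvergence of Frobenius Structures for Monotone Symplectic Manifolds by Quantum Riemann--Roch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bai, Pomerleano and Seidel conjectured that the quantum connection of a closed monotone symplectic manifold has an overconvergent Frobenius structure whose constant term is given by the $p$-adic Gamma class. We prove this for every prime, with the optimal uniform radius. The manifold need not be algebraic or K\"ahler. Along the way, we extend Givental and Tonita's description of the $K$-theoretic two-point function at roots of unity to monotone symplectic manifolds.
\end{abstract}
\maketitle

\section{Introduction}

The quantum connection of a monotone symplectic manifold $X$ is a linear differential equation whose coefficients count holomorphic spheres. If $X$ has a mirror, the equation governs a family of exponential integrals, and Dwork's theory gives it a $p$-adic symmetry. In this paper we establish this symmetry without a mirror.

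Fix a prime $p$ and $\pi\in\C_p$ with $\pi^{p-1}=-p$. Let $A(Q)$ be the small quantum multiplication by $c_1=c_1(TX)$ on $H=H^*(X;\C_p)$, where $Q^d$ records spheres of Chern number $d$. A \emph{Frobenius structure} is a series $\Phi(t)\in\End(H)[\![t]\!]$ such that $\Phi(0)$ is invertible and
\begin{equation}\label{eq:frob}
t\partial_t\Phi(t)+A(\pi t)\Phi(t)=p\,\Phi(t)A(\pi t^p).
\end{equation}
It is determined by $\Phi(0)$, and is called \emph{overconvergent} if its radius of convergence exceeds $1$. Let $\deg$ act as $k$ on $H^{2k}\oplus H^{2k+1}$. Put $\Gamma_p(TX)=\prod_y\Gamma_p(y)$, where $y$ runs over the Chern roots of $TX$ and $\Gamma_p$ is the Taylor series at $0$ of Morita's Gamma function. Bai, Pomerleano and Seidel \cite[Conjecture 1.2]{BPS} predicted that the constant term $\Gamma_p(TX)p^{-\deg}$ always gives an overconvergent structure. Our main result confirms this.

\begin{theorem}\label{thm:main}
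Let $(X,\omega)$ be a closed symplectic manifold with $c_1=[\omega]$, and let $p$ be any prime. The Frobenius structure with $\Phi(0)=\Gamma_p(TX)\,p^{-\deg}$ converges on the disc $|t|<p^{(p-1)/p^2}$.
\end{theorem}

This radius is that of Dwork's exponential $\exp(\pi(t-t^p))$, and it cannot be enlarged (section \ref{sec:example}). The conjecture was stated for odd $p$ and even cohomology; we need neither restriction.

Overconvergent Frobenius structures were constructed by Dwork for $\mathbb P^1$ \cite{Dwork} and by Sperber for $\mathbb P^n$ \cite{Sperber}. In \cite{BPS}, the conjecture is proved for toric Fano varieties and Grassmannians, and is tested numerically on other examples, including non-algebraic twistor spaces. Theorem \ref{thm:main} applies to all of these. A Calabi--Yau counterpart is studied in \cite{BLP}, and the reduction of the quantum connection modulo $p$ in \cite{Chen,PS}. We do not address the second conjecture of \cite{BPS}, on the valuations of the eigenvalues of $\Phi$.

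Our use of a gauge transformation with estimates follows Iritani's work on the convergence of quantum cohomology \cite{Iritani}. He reads the quantum Riemann--Roch theorem of \cite{CG} as a gauge transformation, and controls it by combining two facts \cite[sections 4.1, 5.2]{Iritani}. Fundamental solutions obey factorial estimates in the loop variable, and suitable products of two of them have no pole in that variable. Cauchy's theorem then turns a bound on a circle into a bound inside it. Our argument, on a $p$-adic disc, is similar. The loop variable is the variable $q$ of quantum $K$-theory, and the estimates come from the integrality of indices. The absence of poles comes from the following result.

\begin{theorem}[see section \ref{sec:K} for details]\label{thm:intro}
For $X$ as above, there is a series $\cS(Q,q)\in\End(H)(q)[\![Q]\!]$ with the following properties. Its Taylor coefficients at $q=0$ preserve $\ch K^*(X)$. It degenerates to the fundamental solution of the quantum connection as $q\to1$. For a root of unity $\lambda$ of order $m$, the series
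\[
\cS(Q,q)^{-1}\,g_\lambda\,m^{\deg}\,\cS(Q^m,q^{m^2})
\]
has no pole at $q=\lambda^{-1}$, where $g_\lambda$ is an explicit characteristic class.
\end{theorem}

For projective $X$, the last assertion is part of the adelic characterization of Givental and Tonita \cite{GT}. We use their decomposition of a symmetric curve into a central part and legs, and give a direct proof for two-point functions which works in the symplectic category. The analytic input consists of the gluing theorem and the global Kuranishi charts of Abouzaid, McLean and Smith \cite{AMS1,AMS2}. Cancellation of poles at roots of unity was related to Frobenius structures, for certain symplectic resolutions, by Smirnov \cite{Smirnov} and Koroteev--Smirnov \cite{KS}. The limit $q\to1$ was studied for weak Fano varieties in \cite{MR}.

Section \ref{sec:D} sets up virtual classes and fundamental solutions. Section \ref{sec:K} proves Theorem \ref{thm:intro}, and section \ref{sec:proof} proves Theorem \ref{thm:main}. Two computations are deferred to the Appendix.

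\section{Quantum $D$-modules}\label{sec:D}

We may assume that $X$ is connected, of real dimension $2n$. We fix an embedding $\overline\Q\subset\C_p$ and write $\Psi^m=m^{\deg}$, also on the cohomology of moduli spaces.

\subsection{Virtual classes}\label{sec:vir}
Fix a generic compatible almost complex structure $J$. For a $J$-holomorphic map $u$, the linearized operator $D_u$ is the sum of a complex linear operator, induced by a fixed Hermitian connection on $TX$, and an antilinear term of order zero. We write $E$ for $u^*TX$ with the holomorphic structure given by the first summand.

A \emph{curve} means a connected nodal curve $C$ of genus zero with marked points $x_1,x_2$ and with a non-negative integer weight on each component. Components of weight zero must have at least three special points, and weights add when a node is smoothed. Curves of total weight $d>0$ form the stack $\fM_d=[F_d/PGL_{d+1}]$. Here $F_d$ is the smooth variety of two-pointed genus zero stable maps of degree $d$ to $\mathbb P^d$ whose image spans $\mathbb P^d$. A \emph{map} on $C$ is a $J$-holomorphic map whose Chern number on each component is the weight. By monotonicity, these are exactly the stable maps.

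We need virtual classes for maps with a symmetry. A \emph{base} is a stack $\fB=[B/\G]$, with $B$ a smooth variety and $\G$ reductive, carrying a family of curves $C$ and a fibrewise automorphism $h$ of finite order. Let $Z$ be the space of pairs $(b,u)$, where $b\in B$ and $u$ is an $h$-invariant map on $C_b$. Put $\cZ(\fB)=[Z/\G]$. For all bases used below, $\G$ acts properly on $Z$ with finite stabilizers and compact quotient, by Gromov compactness.

The following construction is that of \cite{AMS1,AMS2}. Let $G\subset\G$ be a maximal compact subgroup. By properness there is a $\G$-equivariant map $\sigma\colon Z\to\G/G\cong i\fg$, unique up to homotopy. Choose a finite dimensional complex representation $V$ of $G$, and an equivariant linear map $e$ from $V$ to the $h$-invariant sections of $\Omega^{0,1}_{C/B}\otimes TX$ over $C\times X$ which vanish near the special points. By the Peter--Weyl theorem we can arrange that $D_u+e$ is surjective on invariant sections along the compact set $\sigma^{-1}(0)$. Let $T$ be a small $G$-invariant neighbourhood of this set in
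\[
\{(b,u,v)\;;\;u\circ h=u,\ \bar\partial_Ju+e(v)=0\}.
\]
The gluing theorem (\cite[Appendix B]{Pardon}, \cite{Swa}) says that $T$ is a topological manifold, locally a product over $B$, with a natural fibrewise smooth structure whose tangent bundle is $\ker(D_u+e)$. (For $h\ne1$, add non-invariant perturbations, apply the theorem to all maps, and take the fixed locus.) We orient $T$ by deforming $D_u$ to its complex linear part. Extend $\sigma$ equivariantly to $T$. The section $(v,\sigma)$ of $V\oplus i\fg$ over $[T/G]$ has zero set $\cZ(\fB)$. Its localized Euler class defines a linear functional $[\cZ(\fB)]^\vir$ on the rational \v Cech cohomology of $\cZ(\fB)$.

\begin{lemma}\label{lem:vir}
{\rm (i)} The class $[\cZ(\fB)]^\vir$ is independent of the choices.

{\rm (ii)} Suppose that the family over $\fB'$ is pulled back along $\varphi\colon\fB'\to\fB$. If $\varphi$ is finite and unramified, then $[\cZ(\fB')]^\vir=\varphi^![\cZ(\fB)]^\vir$. If $\varphi$ is proper and quasi-finite, of constant degree $\kappa$ between stacks of equal dimension, then $\varphi_*[\cZ(\fB')]^\vir=\kappa[\cZ(\fB)]^\vir$.

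{\rm (iii)} Over $\fB'\times\fB''$, glue $x_2\in C'$ to $x_1\in C''$. The virtual class of the glued family is $\Delta^!([\cZ(\fB')]^\vir\times[\cZ(\fB'')]^\vir)$, where $\Delta$ is the diagonal of $X$.

{\rm (iv)} Let $(C,h)$ and $(\bar C,\bar h)$ be families over the same stack. Let $\gamma\colon C\to\bar C$ be a finite map which is \'etale away from the special points and induces an isomorphism $C/h\cong\bar C/\bar h$, compatible with the weights. Then $\bar u\mapsto\bar u\circ\gamma$ identifies the two virtual classes.
\end{lemma}

\begin{proof}
(i) Two choices $V,V'$ are dominated by $V\oplus V'$. The thickening for $V$ is the transverse zero set of the coordinate $v'$ in the larger one, so the Euler classes agree. A homotopy of $\sigma$ does not change the class. Two presentations $[B/\G]$ and $[B'/\G']$ are dominated by their fibre product, and passing to it stabilizes the first chart by $i\fg'$.

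(ii) By the same fibre product, we may assume that $\varphi$ comes from an equivariant map $B'\to B$. With the perturbations pulled back, the thickening over $B'$ is $T\times_BB'$. Both formulas follow because $T\to B$ is locally a projection.

(iii) Take perturbations on the two pieces, so large that evaluation at the node is a fibrewise submersion. The thickening of the glued family is then the transverse preimage of $\Delta$.

(iv) Pull back the perturbations from $\bar C$. They vanish near the branch points of $\gamma$. By removal of singularities, invariant solutions on $\bar C$ and on $C$ correspond bijectively. The same holds for the linearized equations and their deformations to complex linear ones, and the indices agree. So the two oriented charts coincide.
\end{proof}

Characteristic classes of $E$ can be treated algebraically (compare \cite{Coates}). Let $\mathcal A$ be a sufficiently ample line bundle on the universal curve. The spaces $H^0(C,E\otimes\mathcal A)$ generate $E\otimes\mathcal A$, and they form a vector bundle over $\cZ(\fB)$ by linear gluing. Its frame bundle maps continuously to a Quot scheme. Hence $E$ and its index $\chi(C,E)$ are pulled back from the smooth algebraic stack of curves with a vector bundle. Identities between tautological classes on that stack therefore hold on $\cZ(\fB)$. By Lemma \ref{lem:vir} (ii), capping with a class pushed forward from a boundary divisor gives the corresponding class on the virtual cycle of that divisor.

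\subsection{Sectors}
Put $\cZ_d=\cZ(\fM_d)$, with $h=1$. Its virtual tangent class is $T^\vir=\chi(C,E)+T\fM_d$. We write $L_i$, $\psi_i$ and $E_i=\ev_i^*TX$ for the cotangent line, its Chern class and the fibre of $E$ at $x_i$.

The \emph{main chain} of $C$ is the chain of components joining $x_1$ to $x_2$. Its internal nodes are the \emph{main nodes}, and all other nodes are \emph{side nodes}. Let $\iota_k$ be the map which glues $k+1$ curves in a row, and put $\iota=\iota_1$. At a main node, let $\psi_+$ and $\psi_-$ be the cotangent classes on the sides of $x_1$ and $x_2$ respectively. The smoothing line $N$ has Chern class $\varepsilon=-\psi_+-\psi_-$. We use the divisor relations
\begin{equation}\label{eq:LP}
\psi_1+\psi_2=\iota_*1,\qquad \ev_1^*c_1-\ev_2^*c_1+d\psi_1=\iota_*d'',
\end{equation}
where $d''$ is the weight on the side of $x_2$ \cite{LP}. They hold on the stack of curves with a line bundle: twist the bundle by sections and boundary components until it is trivial on the fibres, and compare its restrictions to $x_1$ and $x_2$. For an even class $a$ depending on $\psi_\pm$ and on the image of the node in $X$, the self-intersection formula gives
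\begin{equation}\label{eq:exp}
\exp(\iota_*a)=\sum_{k\ge0}\iota_{k*}\prod_{k\text{ nodes}}\frac{e^{\varepsilon a}-1}{\varepsilon}.
\end{equation}

A \emph{sector} is a connected component of the stack of pairs $(C,h)$, where $C\in\fM_d$ and $h$ is an automorphism of finite order. It is a base, being a component of the quotient of a fixed locus $F_d^h$ by the centralizer of $h$. For given $d$, only finitely many sectors carry invariant maps.

The automorphism $h$ rotates each component of the main chain. Call $(C,h)$ \emph{balanced of type $\lambda$} if $h$ acts on $L_1$ by $\lambda$ and acts trivially on $N$ at every main node. Let $\fN_d^\lambda$ be the union of such sectors, and put $Y_d^\lambda=\cZ(\fN_d^\lambda)$. The gluing map $\iota$ preserves the type, and its normal bundle in $\fN^\lambda_d$ is $N$. A main node at which $h$ acts nontrivially on $N$ persists throughout its sector. Cutting at these nodes identifies the union of all sectors with the union of the products
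\begin{equation}\label{eq:product}
\fN_{d_1}^{\lambda_1}\times\dots\times\fN_{d_k}^{\lambda_k},\qquad \lambda_i\ne\lambda_{i+1}.
\end{equation}

\subsection{Fundamental solutions}
Fix $\lambda$. A collection $\Omega=(\Omega_d)_{d>0}$ of even homology classes on $Y_d^\lambda$ is \emph{multiplicative} if $\iota^!\Omega_d=\sum_{d'+d''=d}\Delta^!(\Omega_{d'}\times\Omega_{d''})$. Put $R=\C_p[\![z]\!][\![Q]\!]$ and $\cH=H[\![z]\!][\![Q]\!]$. Let $f\in\cH$, and let $\kappa(z')$ be a power series with coefficients in $H^{\rm even}$, possibly depending on $z$. For any collection $\Omega$, define
\begin{gather*}
\Omega[\kappa,f]=\sum_{d>0}Q^d\ev_{1*}\bigl(\Omega_d\cap\ev_1^*\kappa(\psi_1)\,\ev_2^*f(-\psi_2)\bigr),\\
I(f)=f+\Omega\Bigl[\frac1{z-z'},f\Bigr],\qquad \Lambda(\Omega)=I(\cH)\subset H(\!(z)\!)[\![Q]\!].
\end{gather*}
For $\ell(z)\in H^{\rm even}[\![z]\!]$, put
\begin{equation}\label{eq:partial}
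\partial\ell=\ev_1^*\ell(\psi_1)-\ev_2^*\ell(-\psi_2)+\iota_*\frac{\ell(\psi_-)-\ell(-\psi_+)}{\varepsilon}.
\end{equation}
In the last term, the coefficients of $\ell$ are pulled back by evaluation at the node. The operation $\partial$ preserves total degree.

\begin{lemma}\label{lem:lattice}
Let $\Omega$ be multiplicative and put $\Lambda=\Lambda(\Omega)$.

{\rm (i)} $\Lambda$ is an $R$-module. If a matrix $M$ has columns in $\Lambda$ and $M|_{Q=0}$ is invertible over $\C_p[\![z]\!]$, then $\Lambda=M\cH$.

{\rm (ii)} The operator $zQ\partial_Q+c_1$ preserves $\Lambda$. For $a\in H$, it sends $I(a)$ to $I(c_1a+Q\partial_Q\Omega[1,a])$.

{\rm (iii)} $\Lambda(\Omega\cap e^{\partial\ell})=e^{\ell(z)}\Lambda$.
\end{lemma}

\begin{proof}
(i) The first relation in \eqref{eq:LP} gives $zI(f)=I(zf+\Omega[1,f])$. The operator $f\mapsto zf+\Omega[1,f]$ is topologically nilpotent modulo each power of $Q$, so $\Lambda$ is an $R$-module. Since $I(f)\equiv f$ modulo $Q$, we have $\Lambda/Q\Lambda=H[\![z]\!]$. The second claim follows by induction on the power of $Q$.

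(ii) The formula follows from the second relation in \eqref{eq:LP} and
\[
\frac{zd+\ev_1^*c_1}{z-\psi_1}=d+\frac{d\psi_1+\ev_1^*c_1}{z-\psi_1}.
\]
The elements $I(a)$ generate $\Lambda$, so the first claim follows by the Leibniz rule.

(iii) Put $g=e^\ell$ and $k(z,z')=(g(z')/g(z)-1)/(z-z')$, which is a power series. Define $Kf=\Omega[k(z,z'),f]$. By \eqref{eq:exp}, the exponential of the last term of \eqref{eq:partial} is $\sum_j\iota_{j*}\prod k(-\psi_+,\psi_-)$. Let $I'$ be the map associated with $\Omega\cap e^{\partial\ell}$. With $\tilde f=\sum_{j\ge0}K^j(g^{-1}f)$, multiplicativity gives
\[
g^{-1}I'(f)=g^{-1}f+\Omega\Bigl[\frac1{z-z'}+k(z,z'),\tilde f\Bigr]=I(\tilde f).
\]
The map $f\mapsto\tilde f$ is a bijection of $\cH$.
\end{proof}

By Lemma \ref{lem:vir}, the classes $[\cZ_d]^\vir$, extended by zero to the other sectors of type $1$, are multiplicative. Define
\[
S(Q)a=a+\sum_{d>0}Q^d\ev_{1*}\Bigl([\cZ_d]^\vir\cap\frac{\ev_2^*a}{1-\psi_1}\Bigr).
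\]
The two-point invariants without $\psi$-classes are the usual counts. Indeed, by monotonicity, generic constraints of complementary dimension meet $\cZ_d$ only in finitely many regular simple spheres \cite[Chapters 6, 7]{MS}, and there the virtual class is the fundamental class. So Lemma \ref{lem:lattice} (ii) at $z=1$ reads $(Q\partial_Q+c_1)S=SA$. The operator $\Phi_0=\Gamma_p(TX)p^{-\deg}$ satisfies $c_1\Phi_0=p\Phi_0c_1$. Hence the solution of \eqref{eq:frob} with constant term $\Phi_0$ is
\begin{equation}\label{eq:Phi}
\Phi(t)=S(\pi t)^{-1}\,\Gamma_p(TX)\,p^{-\deg}\,S(\pi t^p).
\end{equation}

\section{Quantum Riemann--Roch at roots of unity}\label{sec:K}

\subsection{The $K$-theoretic fundamental solution}
Put $\td(y)=y/(1-e^{-y})$. For a virtual bundle $F$ with an action of $h$ and eigenbundles $F_\nu$, let $\ch_hF=\sum_\nu\nu\ch F_\nu$. Let $\Td_h$ be the multiplicative class which assigns $\td(y)$ to a Chern root $y$ of $F_1$, and $(1-\nu^{-1}e^{-y})^{-1}$ to a Chern root of $F_\nu$ for $\nu\ne1$. Define
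\begin{equation}\label{eq:defS}
\cS(Q,q)a=a+\sum_{d>0}Q^d\sum_{\fN}\ev_{1*}\Bigl([\cZ(\fN)]^\vir\cap\frac{\Td_h(T^\vir-E_1)\,\ev_2^*a}{1-q\ch_hL_1}\Bigr),
\end{equation}
where $\fN$ runs over the sectors of weight $d$. The coefficients $\cS_d(q)$ are rational functions with poles only at roots of unity.

\begin{proposition}\label{prop:integral}
The Taylor coefficients of $\cS_d(q)$ at $q=0$ preserve the lattice $\ch K^*(X)$.
\end{proposition}

\begin{proof}
Consider the chart of section \ref{sec:vir} for $\fM_d$. By the smoothing and complex orientation results of \cite{AMS1,AMS2}, a stabilization of it is an almost complex orbifold $\mathcal U$ with a complex bundle $\mathcal E$ and a continuous section. The zero set is $\cZ_d$, and $T\mathcal U-\mathcal E=T^\vir$ there. The Koszul complex of the section is a compactly supported $K$-class. Twist the Dolbeault--Dirac operator by this class and by a class $F\in K^0(\mathcal U)$. The index is an integer, and Kawasaki's theorem \cite{Kawasaki} evaluates it on the inertia orbifold. The fixed loci of the chart are stabilizations of charts for the sectors, so the formula reads
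\[
\sum_\fN\int_{[\cZ(\fN)]^\vir}\ch_h(F)\Td_h(T^\vir)\in\Z .
\]
Take $F=L_1^k\otimes\ev_1^*a\otimes\ev_2^*b$, with $a,b\in K^*(X)$ of the same parity. The claim follows because the pairing $\int_X\ch a\ch b\Td(TX)$ is unimodular on $K^*(X)$ modulo torsion.
\end{proof}

Put $s=1-q$ and $U(Q,q)=s^{\deg}\,\cS(sQ,q)\,s^{-\deg}$.

\begin{proposition}\label{prop:limit}
$U(Q,q)$ is regular at $q=1$, and $U(Q,1)=S(Q)$.
\end{proposition}

\begin{proof}
We first show that every sector has dimension at most $-1$. At a general point of the sector, no node can be smoothed equivariantly. Let the tree of $C/h$ have $e$ edges, and let $v$ be a vertex. Choose a component over $v$, and let $n_v$ be the number of orbits of special points on it under its stabilizer. If the stabilizer acts by a nontrivial rotation, let $k_v$ be the number of fixed points which are not special; otherwise put $k_v=0$. The dimension of the sector is
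\[
\sum_v(n_v+k_v-3)=-1-e+\sum_vk_v .
\]
The special point leading to $x_1$ is fixed, so $k_v\le1$. Moreover $k_v=0$ for the component containing $x_1$, where the point leading to $x_2$ is fixed as well. Thus $\sum_v k_v\le e$, as required.

The invariant part of $\chi(C,E)$ has rank $n+\bar d$, where $\bar d$ is the Chern number of the induced map on $C/h$. If $\bar d=d$, then $h$ is the identity on all non-constant components, and so $h=1$ by stability. Hence the virtual dimension of $\cZ(\fN)$ is at most $n-1+d$, with equality only for $h=1$.

Put $q=e^{-z}$. The expansion of the fraction in \eqref{eq:defS}, without the factor $\ev_2^*a$, has total degree at least $-1$ in $z$ and the cohomology classes. For $h=1$, its part of degree $-1$ is $1/(z-\psi_1)$. So the entry of $\cS_d$ from $\deg=i$ to $\deg=j$ is $O(z^{i-j-d})$, and the coefficient of $z^{i-j-d}$ is the corresponding entry of $S_d$.
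\end{proof}

\subsection{Expansion at a root of unity}
On $Y_d^\lambda$, put
\[
\cN=\iota_*N,\qquad \T=T^\vir-E_1+\cO-\cN,\qquad \Omega_d^\lambda=[Y_d^\lambda]^\vir\cap\Td_h(\T),
\]
where the first push-forward is in $K$-theory. Under gluing at a main node we have
\[
\iota^*(T^\vir-E_1)=(T^\vir-E_1)'+(T^\vir-E_1)''+N,\qquad \iota^*\cN=\cN'+\cN''+N-\cO .
\]
So $\T$ is additive, and $\Omega^\lambda$ is multiplicative by Lemma \ref{lem:vir}. Write $\Lambda^\lambda=\Lambda(\Omega^\lambda)$, and write $I^\lambda$ for the associated map $I$.

\begin{proposition}\label{prop:expansion}
$\Lambda^\lambda=\cS(Q,\lambda^{-1}e^{-z})\,\cH$.
\end{proposition}

\begin{proof}
For roots of unity $\lambda,\mu$, consider the power series
\[
k_{\lambda\mu}(z,z')=\frac1{1-\lambda^{-1}\mu e^{z'-z}}-\frac{\delta_{\lambda\mu}}{z-z'} .
\]
On the product \eqref{eq:product}, the class $\Td_h(T^\vir-E_1)$ has a factor $\Td_h(\T)\Td(\cN)$ for each piece, and a factor $\Td_h(N)=k_{\lambda_i\lambda_{i+1}}(-\psi_+,\psi_-)$ for each connecting node. Since $\ch\cN=\iota_*((e^\varepsilon-1)/\varepsilon)$, formula \eqref{eq:exp} gives, on a piece of type $\lambda$,
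\[
\Td(\cN)=\exp\Bigl(\iota_*\frac{\log\td(\varepsilon)}{\varepsilon}\Bigr)=\sum_{j\ge0}\iota_{j*}\prod k_{\lambda\lambda}(-\psi_+,\psi_-).
\]
Thus \eqref{eq:defS} is a sum over all finite sequences of types, with the kernel $k_{\lambda_i\lambda_{i+1}}$ between consecutive terms. For $a\in H$, define $f_\lambda\in\cH$ recursively in $Q$ by $f_\lambda=a+\sum_\mu\Omega^\mu[k_{\lambda\mu},f_\mu]$. We obtain
\[
\cS(Q,q)a=a+\sum_\mu\Omega^\mu\Bigl[\frac1{1-q\mu e^{z'}},f_\mu\Bigr].
\]
At $q=\lambda^{-1}e^{-z}$, the right hand side is $I^\lambda(f_\lambda)$. Now apply Lemma \ref{lem:lattice} (i).
\end{proof}

\subsection{Adams operation as a gauge transformation}
Let $\lambda$ have order $m>1$. Define power series
\begin{equation}\label{eq:ell}
\alpha_r(z)=\frac{e^{rz}-e^{mz}}{1-e^{mz}},\qquad
\ell_\lambda(y,z)=-\sum_{r=1}^{m-1}\alpha_r(z\partial_y)\log\frac{1-\lambda^{-r}e^{-y}}{1-\lambda^{-r}} .
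\end{equation}
Put $\ell_\lambda(z)=\sum_y\ell_\lambda(y,z)$, summed over the Chern roots of $TX$, and $g_\lambda=e^{\ell_\lambda(z)}$. This is an invertible element of $H^{\rm even}[\![z]\!]$. For $f\in H(\!(z)\!)[\![Q]\!]$, write $f^\sharp=\Psi^mf(Q^m,m^2z)$.

\begin{theorem}\label{thm:adams}
We have $g_\lambda(\Lambda^1)^\sharp\subset\Lambda^\lambda$. Consequently
\[
\cS(Q,\lambda^{-1}e^{-z})^{-1}\,g_\lambda\,\Psi^m\,\cS(Q^m,e^{-m^2z})
\]
and its inverse have entries in $R$.
\end{theorem}

The proof compares $Y^\lambda_{md}$ with $Y^1_d$. Let $(C,h)$ be balanced of type $\lambda$. Its \emph{core} $C^0$ is the connected component of the fixed locus of $h^m$ which contains the main chain. The rest of $C$ consists of \emph{legs}. Each leg is attached at a node where $h^m$ acts nontrivially on the smoothing line, so these nodes persist in the sector. On $C^0$, the automorphism $h$ generates a cyclic group of order $m$, which acts freely away from $x_1,x_2$ and the main nodes. It permutes the legs freely. Invariant maps exist only if the weights on the main chain are divisible by $m$, and we restrict to this open substack. In particular, the total weight is then divisible by $m$.

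Consider the part of $\fN^\lambda_{md}$ with $k$ orbits of legs. Let $\tilde\fN$ be its \'etale cover of degree $k!\,m^k$ obtained by ordering the orbits and choosing a leg in each. Over $\tilde\fN$, attach the $k$ chosen legs to $\bar C^0=C^0/h$, and divide the weights on the main chain by $m$. This gives a curve $\bar C$. Let $\bar h$ be the identity on $\bar C^0$ and $h^m$ on the legs. There is a map $\gamma\colon C\to\bar C$, which is the quotient on the core and is $h^{-j}$ on the $j$-th translate of a chosen leg ($0\le j<m$). It satisfies the hypothesis of Lemma \ref{lem:vir} (iv).

The pair $(\bar C,\bar h)$ defines a map from $\tilde\fN$ onto the part of $\fN_d^1$ with $k$ legs. To recover $C$, one chooses an admissible cyclic cover of $\bar C^0$, totally ramified at $x_1,x_2$ and the main nodes, together with an ordering of the $k$ attaching points and a lift of each. The stack of such covers is proper and quasi-finite over the stack of cores, of degree $1/m$ \cite{ACV}. (On a smooth core the cover is unique and has $m$ automorphisms.) So this map has degree $k!\,m^{k-1}$. Lemma \ref{lem:vir} now gives
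\begin{equation}\label{eq:degree}
\int_{[Y^\lambda_{md}]^\vir}\eta=\frac1m\int_{[Y^1_d]^\vir}\bar\eta
\end{equation}
whenever $\eta$ and $\bar\eta$ have the same pull-back to each $\cZ(\tilde\fN)$. We use bars for classes coming from $Y^1_d$. Thus $\bar\psi_i=m\psi_i$ and $\bar\psi_\pm=m\psi_\pm$, and the divisor of main nodes pulls back with multiplicity $m$.

\begin{lemma}\label{lem:GRR}
On $\cZ(\tilde\fN)$ we have $\ch\T_\nu=\ch\bar\T_{\nu^m}$ if $\nu^m\ne1$, and
\[
\ch\T_{\lambda^r}=\ch\bar\T_1+\partial\bigl(\alpha_r(z)\ch TX\bigr),\qquad 1\le r\le m,
\]
where the subscripts on $\T$ and $\bar\T$ denote eigenvalues.
\end{lemma}

We prove this in section \ref{app:GRR}. Note that $\alpha_m=0$.

\begin{proof}[Proof of Theorem \ref{thm:adams}]
We have $\prod_{\nu^m=\mu}(1-\nu^{-1}e^{-y})=1-\mu^{-1}e^{-my}$. The correction terms in Lemma \ref{lem:GRR} have rank zero. Also, a multiplicative class with logarithm $\tau(y)$ turns the Chern character $\alpha(z)e^y$ into $\exp(\alpha(z\partial_y)\tau(y))$. Hence
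\[
\Td_h(\T)=m^{-\rk\bar\T_1}\,\Psi^m\bigl(\Td_{\bar h}\bar\T\bigr)\,e^{\partial\ell_\lambda}.
\]
A component of $Y_d^1$ has virtual dimension $\rk\bar\T_1+n-1$, so $\ev_{1*}$ lowers $\deg$ by $\rk\bar\T_1-1$. Therefore
\[
\ev_{1*}\bigl([Y^1_d]^\vir\cap m^{-\rk\bar\T_1}\Psi^m\bar\eta\bigr)=m^{-1}\Psi^m\ev_{1*}\bigl([Y^1_d]^\vir\cap\bar\eta\bigr).
\]
For $f\in\cH$, we also have
\[
\ev_2^*f^\sharp(-\psi_2)=\Psi^m\bigl(\ev_2^*f(Q^m,-\bar\psi_2)\bigr),\qquad
\frac1{z-\psi_1}=m^2\,\Psi^m\Bigl(\frac1{m^2z-\bar\psi_1}\Bigr),
\]
where $\Psi^m$ does not act on $z$. Let $I'$ be the map associated with $\Omega^\lambda\cap e^{-\partial\ell_\lambda}$. Together with \eqref{eq:degree}, these formulas give $I'(f^\sharp)=(I^1f)^\sharp$; the factors $m^{-1}$, $m^{-1}$ and $m^2$ cancel. By Lemma \ref{lem:lattice} (iii), the image of $I'$ is $g_\lambda^{-1}\Lambda^\lambda$. This proves the inclusion. The rest follows from Proposition \ref{prop:expansion} and Lemma \ref{lem:lattice} (i).
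\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{Estimates on a $p$-adic disc}
Let $P_m(q)$ be the $m$-th cyclotomic polynomial, and put $[k]=1+q+\dots+q^{k-1}$. We work on the disc
\[
\D=\{q\in\C_p\;;\;|s|<|\pi|^{1/p}\},\qquad s=1-q.
\]
A primitive $p^k$-th root of unity has distance $|\pi|^{1/p^{k-1}}$ from $1$. So the roots of unity in $\D$ are exactly the $p$-th roots. On $\D$ we have $|P_{p^k}|=|p|$ for $k\ge2$, and $|P_m|=1$ if $m$ is not a power of $p$. We measure endomorphisms of $H$ by their largest entry in a basis of $\ch K^*(X)$.

\begin{lemma}\label{lem:estimate}
Let $q\in\D$ with $q^p\ne1$. The coefficients of $Q^d$ in $U(Q,q)$ and in $U(Q,q)^{-1}$ have norm at most
\[
C\,(d+1)^n\,\bigl|\pi[p]\bigr|^{-d/p},
\]
where $C$ depends only on $X$, $|s|$ and $|[p]|$.
\end{lemma}

\begin{proof}
Let $M_d(q)$ be an entry of the coefficient of $Q^d$ in $\cS$ or $\cS^{-1}$. By Proposition \ref{prop:limit}, its pole at $q=1$ has order at most $d+n$. By Theorem \ref{thm:adams}, its pole at a primitive $m$-th root of unity has order at most $d/m+n$, and there is no such pole if $m>d$. Hence
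\[
M_d(q)\prod_{m\le d}P_m(q)^{\lfloor d/m\rfloor+n}
\]
is a polynomial. Its coefficients are integers by Proposition \ref{prop:integral}, so its absolute value on $\D$ is at most $1$. At most $\log_pd$ integers $k\ge2$ satisfy $p^k\le d$, and $\sum_{k\ge2}p^{-k}=1/(p(p-1))$. Thus for $d>0$,
\[
|M_d(q)|\le |s|^{-d-n}\,|[p]|^{-d/p-n}\,|\pi|^{-d/p}\,d^{\,n}.
\]
Passing from $\cS$ to $U$ multiplies by $s^d$ and conjugates by $s^{\deg}$.
\end{proof}

\subsection{A gauge transformation without poles}
On $\D$ we have $|1-q^p|<|\pi|$. So $w=-\log(q^p)$ is analytic, with $|w|=|s[p]|$. Define
\[
v(q)=1-\Bigl(1+\frac1{(p-1)!}\Bigr)\frac{[p]}p,\qquad
c(q)=\frac{p}{v(q)\prod_{r=1}^{p-1}(1-q^r)} .
\]
Wilson's theorem gives $|v-1|<1$ on $\D$. We have $v(1)=-1/(p-1)!$, and $v=c=1$ at the primitive $p$-th roots of unity. Near such a root $\lambda^{-1}$ we use the coordinate $z$ with $q=\lambda^{-1}e^{-z}$, so that $w=pz$ and $q^{p^2}=e^{-p^2z}$.

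The next lemma joins the formal series $g_\lambda$ to the $p$-adic Gamma class. The function in it is a variant of Koblitz's $q$-extension of $\Gamma_p$ \cite{Koblitz}.

\begin{lemma}\label{lem:gamma}
There is an analytic function $\sG\colon\D\to H^{\rm even}$, acting by cup product, with the following properties.

{\rm (i)} $\sG(1)=\Gamma_p(TX)$.

{\rm (ii)} For each primitive $p$-th root of unity $\lambda$, the expansion of $s^{-\deg}\sG s^{\deg}$ at $\lambda^{-1}$ equals $g_\lambda\exp(c_1\log(c)/w)$, up to a unit of $\C_p[\![z]\!]$.
\end{lemma}

See section \ref{app:gamma} for the proof. Now define
\begin{align*}
\cS'(Q,q)&=s^{-\deg}\sG s^{\deg}\,\Psi^p\,\cS(cQ^p,q^{p^2}),\\
W(Q,q)&=s^{\deg}\,\cS(sQ,q)^{-1}\cS'(sQ,q)\,s^{-\deg}=\sum_{d\ge0}W_d(q)Q^d .
\end{align*}
Since $1-q^{p^2}=s[p^2]$, we can rewrite this as
\begin{equation}\label{eq:W}
W=U(Q,q)^{-1}\,\sG(q)\Bigl(\frac p{[p^2]}\Bigr)^{\deg}U(\theta Q^p,q^{p^2})\,[p^2]^{\deg},
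\qquad
\theta=\frac p{v\,[1][2]\cdots[p-1]\,[p^2]} .
\end{equation}

\begin{proposition}\label{prop:W}
Each $W_d$ is analytic on $\D$, and $W(\pi t,1)=\Phi(t)\,p^{2\deg}$.
\end{proposition}

\begin{proof}
For $q\in\D$ we have $|1-q^{p^2}|<|\pi|$. So, by Proposition \ref{prop:limit}, the coefficients of $U(Q,q^{p^2})$ are regular on $\D$. Formula \eqref{eq:W} then shows that $W_d$ is meromorphic, with poles at most at the primitive $p$-th roots of unity.

Let $\lambda^{-1}$ be such a root. Put $\tilde z=p^2z$ and regard $c$ as a power series in $\tilde z$. Then $\log(c)/\tilde z$ is a power series too. By Lemma \ref{lem:lattice} and Proposition \ref{prop:expansion}, the matrix
\[
\exp\Bigl(\frac{\log c}{\tilde z}\bigl(\tilde zQ\partial_Q+c_1\bigr)\Bigr)\cS(Q,e^{-\tilde z})
=\exp\Bigl(\frac{c_1\log c}{\tilde z}\Bigr)\cS(cQ,e^{-\tilde z})
\]
has columns in $\Lambda^1$, written in the variable $\tilde z$. Here the exponential converges $\tilde z$-adically in each degree in $Q$, since $c_1$ is nilpotent. Apply Theorem \ref{thm:adams} with $m=p$, and use $\Psi^pc_1=pc_1\Psi^p$ and $\tilde z=pw$. By Lemma \ref{lem:gamma} (ii), the columns of $\cS'$ lie in $\Lambda^\lambda$. Hence $\cS^{-1}\cS'$ is regular at $\lambda^{-1}$ by Proposition \ref{prop:expansion}, and so is $W$.

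At $q=1$ we have $[p^2]=p^2$ and $\theta=-1/p$. Thus
\[
W(Q,1)=S(Q)^{-1}\,\Gamma_p(TX)\,p^{-\deg}\,S(-Q^p/p)\,p^{2\deg}.
\]
Since $-(\pi t)^p/p=\pi t^p$, the last claim follows from \eqref{eq:Phi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\rho\in|\C_p^\times|$ with $|\pi|<\rho<|\pi|^{1/p}$. On the circle $|s|=\rho$ we have
\[
|[p]|=\rho^{p-1},\qquad|[p^2]|=|p|\rho^{p-1},\qquad|\theta|=\rho^{-(p-1)} .
\]
Put $\beta=(|\pi|\rho^{p-1})^{-1/p}$. By Lemma \ref{lem:estimate}, the coefficient of $Q^d$ in $U(Q,q)^{-1}$ is $O((d+1)^n\beta^d)$, uniformly on the circle.

The point $\tilde q=q^{p^2}$ satisfies $|1-\tilde q|=|p|\rho^p<|\pi|$, and so $|P_p(\tilde q)|=|p|=|\pi|^{p-1}$. By Lemma \ref{lem:estimate} at $\tilde q$, the coefficient of $Q^{pd}$ in $U(\theta Q^p,\tilde q)$ is bounded by a constant times
\[
(d+1)^n|\pi|^{-d}\rho^{-(p-1)d}=(d+1)^n\beta^{pd}.
\]
The other factors in \eqref{eq:W} are bounded on the circle and independent of $Q$. By the ultrametric inequality, $\|W_d(q)\|\le C_\rho(d+1)^{2n}\beta^d$ for $|s|=\rho$.

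Since $W_d$ is analytic on $|s|\le\rho$, the maximum principle gives the same bound at $q=1$. By Proposition \ref{prop:W}, the coefficient of $t^d$ in $\Phi$ therefore satisfies
\[
\|\Phi_d\|\le C'_\rho\,(d+1)^{2n}\,\bigl(|\pi|/\rho\bigr)^{(p-1)d/p}.
\]
As $\rho\to|\pi|^{1/p}$, the number $(\rho/|\pi|)^{(p-1)/p}$ tends to $p^{(p-1)/p^2}$.
\end{proof}

\subsection{Example}\label{sec:example}
Let $X$ be the blowup of $\mathbb P^2$ at a point, with exceptional class $e$. For degree reasons, only spheres of Chern number one contribute to the trace of $A(Q)$. Their contribution to $A(Q)$ is the operator $a\mapsto Q(a\cdot e)e$ on $H^2(X)$. Hence $\operatorname{tr}A(Q)=-Q$, and \eqref{eq:frob} gives
\[
\det\Phi(t)=\det\Phi(0)\,\exp\bigl(\pi(t-t^p)\bigr).
\]
This series has radius of convergence exactly $p^{(p-1)/p^2}$ \cite[Chapter 7]{Robert}. So the radius in Theorem \ref{thm:main} is attained for every $p$.

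\section{Appendix}

\subsection{Proof of Lemma \ref{lem:GRR}}\label{app:GRR}
Cut $C$ at the nodes where the legs are attached, and let $x'\subset C^0$ be the divisor of attaching points. Put $\omega^{\log}=\omega_{C^0}(x_1+x_2)$. Let $N_{\rm side}$ be the sheaf of smoothing lines along the side nodes of $C^0$. The deformation theory of pointed nodal curves gives
\[
\T=\chi(C^0,E+\cW)-E_1+(\text{leg terms}),\qquad
\cW=\cO-\omega^{\log}(x')^{-1}+N_{\rm side}.
\]
Each leg contributes its own virtual tangent class, plus the smoothing line of its node, minus the fibre of $E$ there. The leg terms of $\T$ are induced from those of $\bar\T$ along $\langle h^m\rangle\subset\langle h\rangle$. So their $\nu$-eigenbundle is the $\nu^m$-eigenbundle of the leg terms of $\bar\T$.

It remains to treat the core, where $h^m=1$. Both $E$ and $\cW$ are pulled back from the corresponding classes on $\bar C^0$. The class $\cW$ restricts to zero at $x_1,x_2$ and the main nodes, because the residue trivializes $\omega^{\log}$ there. Let $F=\gamma^*\bar F$ be $E$ or $\cW$, and write $F|_i$ for its restriction to $x_i$. It suffices to prove
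\begin{equation}\label{eq:core}
\ch\bigl(\chi(C^0,F)-F|_1\bigr)_{\lambda^r}=\ch\bigl(\chi(\bar C^0,\bar F)-F|_1\bigr)+\partial(\alpha_r\ch F)
\end{equation}
for $1\le r\le m$. In $\partial$, the class $\ch F$ is restricted to the relevant marked point or node. By section \ref{sec:vir}, we may work over the algebraic stack of covers with a vector bundle on $\bar C^0$. This stack and the total space of $C^0$ over it are smooth.

Let $h^j\ne1$ act on $L_1$ by $\zeta$. Its fixed locus consists of $x_1,x_2$ and the main nodes. In the Lefschetz--Riemann--Roch formula \cite{BFQ}, these contribute
\[
\frac{\ch F|_1}{1-\zeta e^{\psi_1}}+\frac{\ch F|_2}{1-\zeta^{-1}e^{\psi_2}}
+\iota_*\frac{(1-e^{-\varepsilon})\ch F}{\varepsilon\,(1-\zeta^{-1}e^{\psi_+})(1-\zeta e^{\psi_-})}.
\]
Using $\frac{1-ab}{(1-a)(1-b)}=\frac1{1-a}+\frac1{1-b}-1$, we obtain
\begin{equation}\label{eq:trace}
\ch_{h^j}\chi(C^0,F)=\partial\Bigl(\frac{\ch F}{1-\zeta e^z}\Bigr)+\ch F|_2 .
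\end{equation}
For the identity element we use Grothendieck--Riemann--Roch. The relative Todd class is $\Theta=\Td((\omega^{\log})^{-1}-N_{\rm side})$ plus terms supported at $x_1,x_2$ and the main nodes. As in \cite{CG}, the term at $x_i$ is $b(\psi_i)$ and the term at a main node is $(b(\psi_+)+b(\psi_-)-1)/\varepsilon$, where $b(z)=(1-e^z)^{-1}+z^{-1}$. Since $b(z)+b(-z)=1$, we get
\[
\ch\chi(C^0,F)=\int_{\rm fibre}\Theta\ch F+\partial(b\ch F)+\ch F|_2 .
\]
The same formula holds for $\bar C^0$. After pull-back, its term involving $\partial$ becomes $\partial(b(mz)\ch F)$. Its fibre integral is $1/m$ times the one above, because $\Theta=\gamma^*\bar\Theta$. Hence
\[
\ch\chi(C^0,F)=m\ch\chi(\bar C^0,\bar F)+\partial\Bigl(\Bigl(\frac1{1-e^z}-\frac m{1-e^{mz}}\Bigr)\ch F\Bigr)+(1-m)\ch F|_2 .
\]
Combine this with \eqref{eq:trace} by Fourier inversion, using
\[
\frac1m\sum_{\zeta^m=1}\frac{\zeta^{-r}}{1-\zeta e^z}=\frac{e^{rz}}{1-e^{mz}}\qquad(0\le r<m).
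\]
For $0\le r<m$, we find
\[
\ch\chi(C^0,F)_{\lambda^r}=\ch\chi(\bar C^0,\bar F)+\partial\bigl((\alpha_r-1)\ch F\bigr)-(1-\delta_{r0})\ch F|_2 .
\]
We have $\alpha_0=1$ and $\partial(\ch F)=\ch F|_1-\ch F|_2$, and $h$ acts trivially on $F|_1$. So this is \eqref{eq:core}. \qed

\subsection{Proof of Lemma \ref{lem:gamma}}\label{app:gamma}
We use Iwasawa's branch of the logarithm. Put $\varpi=w/s$. This function is analytic on $\D$, equals $p$ at $q=1$, and vanishes exactly at the primitive $p$-th roots of unity, to first order. Define
\begin{gather*}
\tau(y)=\log\frac{1-e^{-py}}{p(1-e^{-y})},\\
F(\xi,q)=\sum_{r=1}^{p-1}\log\frac{1-q^re^{-s\xi}}{1-q^r}-\log v(q)-\tau(s\xi+w)=\sum_{k\ge0}F_k(q)\xi^k .
\end{gather*}
Let $|\pi|<\rho<|\pi|^{1/p}$, and choose $\rho'$ with $\rho^{p-1}<\rho'<|\pi|/\rho$. In particular $\rho'<1$. Suppose that $|s|\le\rho$ and $|\xi|\le\rho'$. Then $|s\xi|$ and $|w|$ are less than $|\pi|$, which is within the range of convergence of $\exp$ and $\tau$. The argument of the $r$-th logarithm is $1+q^r(1-e^{-s\xi})/(s[r])$, which lies within $\rho'$ of $1$. So $F$ is analytic on this polydisc, and $|F_k|\le C\rho'^{-k}$.

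With the Bernoulli polynomials $B_k$, put
\[
\mathcal L(\xi,q)=\sum_{k\ge0}F_k(q)\,\varpi^k\,\frac{B_{k+1}(\xi/\varpi)-B_{k+1}(0)}{k+1}.
\]
We have $|\varpi|\le\rho^{p-1}<\rho'$, and the Bernoulli numbers have absolute value at most $p$. So the coefficient of each power of $\xi$ in $\varpi\mathcal L$ is a uniformly convergent series on $|s|\le\rho$. By construction,
\begin{equation}\label{eq:difference}
\mathcal L(\xi+\varpi,q)-\mathcal L(\xi,q)=F(\xi,q),\qquad\mathcal L(0,q)=0 .
\end{equation}
Define $\sG(q)=\exp\sum_y\mathcal L(y,q)$, summed over the Chern roots of $TX$. As the roots are nilpotent, $\sG$ is meromorphic on $\D$, with poles at most at the zeros of $\varpi$.

At $q=1$ we have $\varpi=p$ and $F(\xi,1)=\sum_{r=1}^{p-1}\log(\xi+r)$. The series $\mathcal L(\xi,1)$ converges for $|\xi|<\rho'$, hence on $p\Z_p$. For a positive integer $j$, equation \eqref{eq:difference} gives
\[
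\mathcal L(pj,1)=\sum_{0<i<pj,\ p\nmid i}\log i=\log\Gamma_p(pj).
\]
By continuity, $\mathcal L(\xi,1)=\log\Gamma_p(\xi)$ on $p\Z_p$. This proves (i).

Now expand at $q=\lambda^{-1}e^{-z}$, where $w=pz$. From \eqref{eq:ell} and $\prod_{r=1}^{p-1}(1-\lambda^{-r})=p$, we obtain
\[
\ell_\lambda(y+w,z)-\ell_\lambda(y,z)=\log\Bigl(\frac1p\prod_{r=1}^{p-1}(1-q^re^{-y})\Bigr)-\tau(y+w).
\]
Adding $\log c$ to the right hand side gives $F(y/s,q)$. Therefore $\ell_\lambda(y,z)+y\log(c)/w$ and $\mathcal L(y/s,q)$ satisfy the same difference equation in $z^{-1}\C_p[\![y,z]\!]$. The operator $e^{w\partial_y}-1$ is $w\partial_y$ times an invertible operator. So the two series differ by a function of $z$ alone, namely $\ell_\lambda(0,z)\in\C_p[\![z]\!]$. Summing over the Chern roots gives (ii), with the unit $\exp(n\ell_\lambda(0,z))$; this is well defined because $\ell_\lambda(0,0)=0$. In particular, $\sG$ has no pole at $\lambda^{-1}$. \qed

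\end{document}
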